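\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\orb}{\mathrm{orb}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{On the smooth locus of stable Godeaux surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the topological fundamental group of the smooth locus of a stable surface $X$ with T-singularities. If the orbifold Euler number of $X$ exceeds $2K_X^2$, we prove that this group is finite, or is the orbifold group of a curve up to a finite kernel. The bound is sharp, and residual finiteness is not assumed. For stable Godeaux surfaces we deduce that the group is finite under an explicit bound on the singularities. Under a stronger bound, we show that it equals $\ZZ/3$ for every degeneration of $\ZZ/3$-Godeaux surfaces.
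\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A Godeaux surface is a minimal complex surface of general type with $K^2=\chi=1$. Its torsion group is $\ZZ/n$ with $n\le5$ \cite{Miy,R}. The topological fundamental group agrees with the torsion group for $n=4,5$ by Reid \cite{R}, for $n=3$ by Coughlan and Urz\'ua \cite{CU}, and for $n=2$ by Dias and Rito \cite{DR}. Each of these results rests on an explicit description of the moduli space.

The proof in \cite{CU} goes through a particular stable surface $X$ with a $\frac14(1,1)$ point, and computes the fundamental group of its smooth locus $X^0$. In general $\pi_1(X^0)$ surjects onto the fundamental group of a smoothing, but it can be much larger, and it varies within a component of the moduli space. It has order $10$ for Barlow's surface with four nodes \cite{Bar}. It has order $32000$ for a Godeaux surface with singularities $2A_1+2A_3$ found by Borisov and Rito \cite{BR}. It is infinite for the Godeaux surface with four cusps which is a quotient of a fake projective plane \cite{BF}. In this article we control $\pi_1(X^0)$ in terms of the singularities alone.

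By a \emph{T-surface} we mean a projective surface $X$ with $K_X$ ample whose singularities are T-singularities, that is, Du Val or of type $\frac1{dn^2}(1,dna-1)$ with $\gcd(n,a)=1$. These are the quotient singularities which occur on KSBA degenerations \cite{KSB}. For a singular point $p$, let $G_p$ be the local fundamental group, and let $d_p-1$ be the Milnor number of a $\mathbb Q$-Gorenstein smoothing. Thus $d_p=d$ in the cyclic case, and $d_p=k+1$ for $A_k,D_k,E_k$. We put
\[\delta(X)=\sum_p\Big(d_p-\frac1{|G_p|}\Big).\]
A node contributes $3/2$, a cusp $8/3$, and a Wahl singularity ($d=1$) less than $1$.

\begin{thm}\label{A}
Let $X$ be a T-surface with a $\mathbb Q$-Gorenstein smoothing to a Godeaux surface with torsion $\ZZ/3$. Suppose that $\delta(X)<8/3$, or that $X$ has Du Val singularities and $\delta(X)<6$. Then $\pi_1(X^0)=\ZZ/3$.
\end{thm}

The case $\delta=0$ is the main theorem of \cite{CU}, which we do not use. Theorem \ref{A} covers every degeneration with one or two Wahl singularities of arbitrary index. It also covers all the stable $\ZZ/3$-Godeaux surfaces constructed in \cite{CU}, which have $\delta\le91/36$. For finiteness we need no assumption on torsion or smoothability.

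\begin{thm}\label{B}
Let $X$ be a T-surface with $K_X^2=\chi(\cO_X)=1$. Suppose that $\delta(X)<6$, or that $X$ has Du Val singularities and $\delta(X)<9$. Then $\pi_1(X^0)$ is finite.
\end{thm}

This applies, for example, to six Wahl singularities, five nodes, three cusps, or any single Du Val singularity. Both results come from the following, which holds for all values of the invariants.

\begin{thm}\label{C}
Let $X$ be a T-surface with
\begin{equation}\label{hyp}
K_X^2<4\chi(\cO_X)-\tfrac13\delta(X).
\end{equation}
Then either $\pi_1(X^0)$ is finite, or there is a fibration $X\to B$ onto a curve such that the surjection $\pi_1(X^0)\to\pi_1^{\orb}(B)$ has finite kernel. If $K_X^2<2\chi(\cO_X)-\frac16\delta(X)$, then $\pi_1(X^0)$ is finite.
\end{thm}

The orbifold structure on $B$ is given by the multiplicities of the fibres as Weil divisors. Inequality \eqref{hyp} says that $e_{\orb}(X)>2K_X^2$. It cannot be weakened: double covers of abelian surfaces have $K^2=4\chi$, and every projective group occurs with $K^2/\chi$ arbitrarily close to $4$ \cite{FL}. We do not classify the groups when equality holds in \eqref{hyp}. Nor do we know the best constants in Theorems \ref{A} and \ref{B}; the example with infinite group above has $\delta=32/3$.

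For smooth $X$, Theorem \ref{C} is the topological form of a conjecture of Reid \cite{R2}; see \cite{FL}. For the algebraic fundamental group of a smooth surface, the conjecture was proved by Horikawa and Reid when $K^2<3\chi$, and it follows from Pardini's proof of the Severi inequality \cite{P} when some finite \'etale cover is irregular; see \cite{MP} for an account. Those arguments use finite covers, which may not detect an infinite group at all \cite{HW}.

We work instead with $L^2$ canonical forms on the infinite cover, following Gromov \cite{Gro} and Koll\'ar \cite{K}. In Section \ref{s2} we reduce to the case where this cover contains few compact curves. In Section \ref{s3} we prescribe jets of canonical forms at a random infinite set of points, so that near those points the canonical system looks like a Veronese system on $\PP^2$. We then compare the residue relation on the intersection of two random canonical curves with the rank of a Koszul map on $\PP^2$. The residue relation is the one underlying Castelnuovo's inequality. The use of a Koszul map to bound a number of points from below is borrowed from the Koszul flattenings of Landsberg and Ottaviani \cite{LO}; see also \cite{Gre}. The three theorems are deduced in Section \ref{s4}.

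\section{Coverings of stable surfaces}\label{s2}

\subsection{Noether's formula for a covering}
Let $X$ be a T-surface and $\pi_1(X^0)\to\Gamma$ a surjection. The corresponding covering of $X^0$ extends to a normal analytic surface $Y$ with a proper action of $\Gamma$ and $Y/\Gamma=X$. Let $m_p$ be the order of the image of $G_p$ in $\Gamma$. Over $p$, the surface $Y$ is locally $\C^2/\ker(G_p\to\Gamma)$. This is smooth or a T-singularity, because $\frac1N(1,q)$ is a T-singularity exactly when $N$ divides $(q+1)^2$. Write $d_p'$ for its invariant $d$, with $d'_p=1$ at a smooth point. Let $M\to Y$ be the minimal resolution, and put
\begin{equation}\label{chi}
\chi_\Gamma=\chi(\cO_X)-\frac1{12}\sum_p\Big(d_p-\frac{d'_p}{m_p}\Big)\ \ge\ \chi(\cO_X)-\frac{\delta(X)}{12}.
\end{equation}

\begin{lem}\label{index}
If $\Gamma$ is finite, then $\chi(\cO_Y)=|\Gamma|\chi_\Gamma$. If $\Gamma$ is infinite, then the space $H^0_{(2)}(K_M)$ of $L^2$ holomorphic $2$-forms has von Neumann dimension at least $\chi_\Gamma$.
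\end{lem}

\begin{proof}
On the minimal resolution of a T-singularity, the exceptional set $E$ and the discrepancy divisor $\Delta$ satisfy $\Delta^2+e(E)=d$. Hence the orbifold $M/\Gamma$ has
\[c_1^2+c_2=K_X^2+e(X^0)+\sum_p d'_p/m_p.\]
For the trivial group this reads $12\chi(\cO_X)=K_X^2+e(X^0)+\sum d_p$. So $\chi_\Gamma$ is the integral of the Todd form over $M/\Gamma$, and the first claim follows. By the $L^2$ index theorem, due to Atiyah \cite{At} for free actions and to Wang \cite{W} for proper cocompact ones, $\chi_\Gamma=\sum(-1)^i\dim_\Gamma H^i_{(2)}(K_M)$. The term with $i=2$ is dual to the space of $L^2$ holomorphic functions. When $\Gamma$ is infinite, such functions tend to zero at infinity, and so vanish.
\end{proof}

\subsection{Compact curves}
A \emph{periodic surface} is a connected complex surface $M$ with a faithful, proper and cocompact action of an infinite discrete group $\Gamma$, which admits an equivariant line bundle $A$ with an invariant metric of positive curvature. The surface $M$ above is periodic when $\Gamma$ is infinite, since $M/\Gamma$ is projective. So are its blow-ups at orbits. All metrics will be invariant, and $dd^c=\frac i{2\pi}\partial\bar\partial$.

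For a Hilbert space $W$ of holomorphic sections, write $b_W=\sum|e_i|^2$, where $(e_i)$ is an orthonormal basis. By H\"ormander's theorem \cite[Ch.~VIII]{Dem}, after replacing $A$ by a power we may assume that $H=H^0_{(2)}(A)$ has no base points. Then $b_H$ is positive and invariant. Each element of $H$ tends to zero at infinity with all its derivatives, so $H$ is infinite dimensional. The next lemma is a form of Nori's weak Lefschetz argument \cite{N,NR}.

\begin{lem}\label{neg}
The intersection form on compact divisors of a periodic surface is negative semidefinite.
\end{lem}

\begin{proof}
Otherwise, the Perron--Frobenius theorem gives a compact effective divisor $D\neq0$ with $D\cdot C>0$ for each component $C$ of $D$. Then $H^0(D,A(-jD))=0$ for $j\gg0$. Filtering by the order of vanishing along $D$ shows that $H$ is finite dimensional, a contradiction.
\end{proof}

\begin{prop}\label{fib}
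Suppose that $\Gamma=\pi_1(X^0)$ is infinite and that $M$ contains uncountably many irreducible compact curves. Then there is a fibration $X\to B$ such that $\Gamma\to\pi_1^{\orb}(B)$ has finite kernel.
\end{prop}

\begin{proof}
Uncountably many of the curves have the same class in $H_2(M,\ZZ)$. This class has nonnegative square, so by Lemma \ref{neg} it is orthogonal to every compact curve. Thus each curve in the class is disjoint from all other compact curves, including its own translates and the exceptional curves. Their images give uncountably many pairwise disjoint curves on $X$. Infinitely many of these belong to one algebraic family, and so are smooth fibres of a fibration $X\to B$. Such a fibre $F$ has a compact lift, so $\pi_1(F)$ has finite image in $\Gamma$. We conclude by the exact sequence $\pi_1(F)\to\pi_1(X^0)\to\pi_1^{\orb}(B)\to1$; see \cite{CKO}.
\end{proof}

In the opposite case Seshadri constants are infinite in the following sense; compare \cite{DD} for finite covers. Let $\omega_0\ge0$ be the curvature of the metric $|\cdot|^2/b_H$ on $A$, and fix an invariant K\"ahler form $\omega\ge2\omega_0$.

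\begin{lem}\label{sesh}
Let $x_0$ be a point of a periodic surface $M$ which lies on no compact curve. For every $k\ge1$ there is a compact set $Q\subset M$ such that every closed positive $(1,1)$-current $T$, with Lelong number $\ell$ at $x_0$, satisfies $\int_QT\wedge\omega\ge k\ell$.
\end{lem}

\begin{proof}
The subspace $H_k\subset H$ of sections vanishing to order at least $k$ at $x_0$ has finite codimension. So $u=\log(b_{H_k}/b_H)$ tends to zero at infinity in the $C^2$ sense, and $dd^cu\ge-\omega_0$. The poles of $u$ form a compact analytic set, in which $x_0$ is isolated. Outside a small ball around $x_0$, replace $u$ by its maximum with a very negative constant, and then cut it off far away. We obtain a function $\psi$ with compact support and a single pole, such that $dd^c\psi\ge-\omega$ and $\psi\le k\log|z-x_0|^2+O(1)$ near $x_0$.

Let $Q$ be a compact neighbourhood of the support. By Stokes' theorem, $\int_QT\wedge\omega$ is the mass on $Q$ of the positive measure $T\wedge(\omega+dd^c\psi)$. Its mass at $x_0$ is at least $k\ell$, by the comparison theorem for Lelong numbers \cite[Ch.~III]{Dem}.
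\end{proof}

\section{A Severi inequality for periodic surfaces}\label{s3}
This section proves the following. Intersection numbers of equivariant line bundles are taken on $M/\Gamma$.

\begin{thm}\label{severi}
Let $M$ be a periodic surface with only countably many irreducible compact curves. Let $L$ be an equivariant line bundle generated by $V=H^0_{(2)}(L)$, and suppose that $K_M\otimes L^{-1}$ has an invariant holomorphic section $\sigma\ne0$. Then $L^2\ge4\dim_\Gamma V$.
\end{thm}

We write $r=\dim_\Gamma V$, and $\Theta$ for the curvature form of $L$.

\subsection{Random linear systems}
All random objects below are measurable and equivariant functions on a probability space $\Omega$ with a measure preserving action of $\Gamma$. We enlarge $\Omega$ when needed. Fix $c\ge0$ in $C_c^\infty(M)$ with $\sum_\gamma\gamma^*c=1$. The \emph{mean} of a random measure $\mu$ on $M$ is $\langle\mu\rangle=\EE\int c\,d\mu$. The \emph{density} of a random discrete set is the mean of its counting measure. If a random $3$-form $\alpha$ is bounded with its derivatives, then $\EE\alpha$ is invariant, and so
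\begin{equation}\label{stokes}
\langle d\alpha\rangle=0.
\end{equation}

A \emph{module} is a random closed subspace, either of a finite sum of copies of $V$, or of an orthogonal sum $\bigoplus_{z\in Z}E_z$. Here $Z$ is a random discrete set of points with trivial stabiliser, and the $E_z$ are finite dimensional. If $p$ is the projection onto a module, its \emph{dimension} is $\EE\operatorname{tr}(\sqrt c\,p\sqrt c)$. Thus $\dim V=r$, and $\bigoplus_{z\in Z}\C^n$ has dimension $n$ times the density of $Z$.

This is the von Neumann dimension over $L^\infty(\Omega)\rtimes\Gamma$, and it has the usual properties \cite{L}. Let $S$ be a uniformly bounded random operator between modules. Its \emph{rank} is the dimension of the closure of its image, and the rank plus $\dim\ker S$ is the dimension of the source. Put $\|S\|_2^2=\EE\operatorname{tr}(\sqrt c\,S^*S\sqrt c)$. If $\|Sv\|\ge\|v\|/R$ on a submodule, then that submodule has dimension at most $R^2\|S\|_2^2$.

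Let $J^m_x$ denote the space of $m$-jets of sections of $L$ at $x$.

\begin{lem}\label{jets}
Let $W\subset V$ be a module and $m\ge1$. Almost surely, either $W=0$, or $W\to J_x^m$ is surjective for $x$ outside a proper analytic subset of $M$.
\end{lem}

\begin{proof}
Suppose not. Conditioning on an invariant event, we may assume that almost surely $W\ne0$ and $W\to J^m_x$ is nowhere surjective. Then $\rho=\dim W>0$. On some open set, the sections in $W$ are killed by a nonzero holomorphic differential operator of order at most $m$. The derivatives of this operator of order at most $n-m$ are independent wherever its symbol is nonzero. Hence, for $n\ge m$, the rank of $W\to J^n_x$ is at most
\[\binom{n+2}2-\binom{n-m+2}2\le m(n+1).\]
This holds on an open set, and therefore at every point.

Choose $x_0$ with trivial stabiliser and on no compact curve. For large $n$, select each $\gamma\in\Gamma$ independently with probability $p=\rho/(2m(n+1))$. Let $W'\subset W$ consist of the sections with zero $n$-jet at $\gamma x_0$ for all selected $\gamma$. Then $\dim W'\ge\rho/2$. We condition on the invariant event $W'\ne0$. This does not change the law of the selection, because Bernoulli shifts are ergodic.

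The current $T=\Theta+dd^c\log b_{W'}$ is the weak limit, as $\varepsilon\to0$, of the semipositive forms $\Theta+dd^c\log(b_{W'}+\varepsilon b_V)$. By \eqref{stokes} and Fatou's lemma, $\langle T\wedge\omega\rangle\le\langle\Theta\wedge\omega\rangle$. On the other hand, $T$ has Lelong number at least $n+1$ at each selected point. Fix $k$, take $Q$ as in Lemma \ref{sesh}, and let $a$ be the number of $\gamma\neq1$ with $\gamma Q\cap Q\ne\emptyset$. We count only the selected translates of $Q$ which meet no other selected translate. This gives
\[\langle T\wedge\omega\rangle\ge p(1-p)^a\,k(n+1)=(1-p)^a\,\frac{k\rho}{2m}.\]
Letting first $n$ and then $k$ tend to infinity, we get a contradiction.
\end{proof}

From now on, fix $m\ge2$ and put $w=\binom{m+2}2$. Choose coordinate balls $U\Subset U'\Subset M$ such that the translates of $U'$ are disjoint, and trivialise $L$ near the closure of $U'$. We transport the coordinates and the trivialisation by $\Gamma$. Let $\Pi$ be the Poisson process of density $\nu$ on $\bigcup\gamma U$, whose intensity is a multiple of Lebesgue measure.

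\begin{prop}\label{interp}
Suppose that $\nu w<r$. Almost surely, for each $x\in\Pi$ and each $m$-jet at $x$, there is a section in $V$ with that jet at $x$ and with zero $m$-jet at all other points of $\Pi$.
\end{prop}

\begin{proof}
Let $W(\Pi)\subset V$ consist of the sections with zero $m$-jet along $\Pi$. It is the kernel of a bounded operator $V\to\bigoplus_{x\in\Pi}J_x^m$: divide the jet at $x\in\gamma U$ by the number of points of $\Pi$ in $\gamma U$. So $\dim W(\Pi)\ge r-\nu w>0$, and by ergodicity $W(\Pi)\ne0$ almost surely.

Let $h(x,\Pi)$ be $1$ if $W(\Pi)\to J^m_x$ is not surjective, and $0$ otherwise. By Lemma \ref{jets}, $h$ vanishes almost everywhere. The Mecke formula \cite[Theorem 4.1]{LP} says that $\EE\sum_{x\in\Pi}h(x,\Pi\setminus\{x\})$ is the integral of $\EE\,h(x,\Pi)$ against the intensity. It is therefore zero.
\end{proof}

\subsection{The residue relation}
Let $\Lambda=\bigwedge^\bullet\C^w$, which has dimension $2^w$. For $v\ne0$ in $\C^w$, put $\Lambda_v=\Lambda/(v\wedge\Lambda)$. It has dimension $2^{w-1}$ and depends only on the line spanned by $v$. Write $[\,\cdot\,]$ for the coefficient in top degree. Then $(a,b)\mapsto[a\wedge v\wedge b]$ is a bilinear form on $\Lambda_v$, whose matrix in an orthonormal basis is $|v|$ times a unitary matrix.

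Let $t>0$, and let $S$ be a uniformly bounded random operator from a module to $V$. Conditionally on $S$, we consider the Gaussian holomorphic section
\begin{equation}\label{gauss}
t\sum_i\xi_ie_i+\sum_j\xi'_j\,Se'_j
\end{equation}
of $L$. Here $(e_i)$ and $(e'_j)$ are orthonormal bases of $V$ and of the source of $S$, and the coefficients are independent standard complex Gaussians. Its law does not depend on the bases. Its pointwise variance $b$ is at least $t^2\min b_V>0$, and $b$ and the variances of all derivatives are uniformly bounded.

Let $s_1,s_2,\phi_1,\dots,\phi_w$ be conditionally independent copies of \eqref{gauss}. Put $s=(s_1,s_2)$, $\phi=(\phi_1,\dots,\phi_w)$ and $Z=\{s=0\}$. Almost surely, each $z\in Z$ has trivial stabiliser, and $\sigma$, $\phi$ and $J=\nabla s_1\wedge\nabla s_2$ are nonzero at $z$.

\begin{prop}\label{upper}
Let $Z_0\subset Z$ be a random subset with a uniformly bounded number of points in each unit ball. Then the evaluation map
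\[\Lambda\otimes V\longrightarrow\bigoplus_{z\in Z_0}\Lambda_{\phi(z)}\otimes L_z\]
has rank at most $2^{w-2}L^2$.
\end{prop}

\begin{proof}
Conditionally on $S$, the expected counting measure of $Z$ is $(\Theta+dd^c\log b)^2$, by the Poincar\'e--Lelong formula; see \cite{SZ}. By \eqref{stokes}, $Z$ has density $L^2$. The real Jacobian of $s$ at a zero is $|J|^2$. So the Kac--Rice formula \cite[Ch.~6]{AW} and the bounds on the variances give, for $f\in V$,
\begin{equation}\label{rice}
\EE\sum_{z\in Z}\frac{|\sigma||\phi||f|^2}{|J|}(z)\le C\|f\|^2.
\end{equation}

Fix $f,g\in V$ and $1\le i\le w$. Then $\eta=\sigma fg\phi_i$ is a holomorphic section of $K_M\otimes L^{2}$. We claim that almost surely
\begin{equation}\label{res}
\sum_{z\in Z}\frac{\eta}{J}(z)=0.
\end{equation}
The sum converges absolutely by \eqref{rice}. Consider the Bochner--Martinelli form
\[\beta=\frac{\bar s_1\,d\bar s_2-\bar s_2\,d\bar s_1}{(|s_1|^2+|s_2|^2)^2},\]
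written in a local trivialisation. It is a global $(0,1)$-form with values in $L^{-2}$. Up to a constant factor, the current $d(\eta\wedge\beta)$ is the sum of the point masses $(\eta/J)(z)$ over $z\in Z$; see \cite[Ch.~5]{GH}. We have $|\beta|\le C|\nabla s|/|s|^3$. Since $s(z)$ is a Gaussian vector in $\C^2$, the moments $\EE|s(z)|^{-q}$ are bounded for $0<q<4$. So $\EE|\beta|$ is bounded, by H\"older's inequality. Take cutoff functions $\theta_n\nearrow1$ with $|d\theta_n|\le1/n$. Then
\[\EE\,\Big|\sum_{z\in Z}\theta_n(z)\frac\eta J(z)\Big|\le\frac Cn\|f\|\,\|g\|,\]
and \eqref{res} follows.

Let $\cE=\bigoplus_{z\in Z}\Lambda_{\phi(z)}\otimes L_z$, where the squared norm at $z$ is multiplied by the weight $|\sigma||\phi|/|J|$. It has dimension $2^{w-1}L^2$. With these weights, the bilinear form
\[(a,a')\longmapsto\sum_{z\in Z}\frac{\sigma\,[a_z\wedge\phi\wedge a'_z]}{J}(z)\]
is given by an antiunitary operator $I$ on $\cE$ which preserves each summand. Fix a countable invariant dense subset $V_0\subset V$. By \eqref{rice}, each $\lambda\otimes f$ with $\lambda\in\Lambda$ and $f\in V_0$ defines an element of $\cE$. Let $\cH$ be the closed span of these elements. By \eqref{res}, $I\cH$ is orthogonal to $\cH$. Hence $\dim\cH\le\frac12\dim\cE=2^{w-2}L^2$.

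Projecting to the summands over $Z_0$ does not increase the dimension. Removing the weights does not change it, because the weighted and unweighted sums both inject boundedly into the sum formed with the smaller weight at each point.
\end{proof}

\subsection{A Koszul map on the plane}
Let $P$ be the space of polynomials of degree at most $m$ on $\C^2$, so that $\dim P=w$.

\begin{prop}\label{plane}
Let $q=(q_1,\dots,q_w)$ be a basis of $P$, and let $p_1,p_2\in P$ have exactly $m^2$ common zeros. Then the evaluation map
\[\Lambda\otimes P\longrightarrow\bigoplus_{p_1(u)=p_2(u)=0}\Lambda_{q(u)}\]
has rank at least $2^w(w-6m^{3/2})$.
\end{prop}

\begin{proof}
On $\PP^2$, let $\mathcal Q$ be the cokernel of $q\colon\cO(-m)\to\cO^w$, and put $\cS=\bigwedge^\bullet\mathcal Q$. Then $\cS^\vee\cong\cS(-m)$, and there is an exact sequence
\[0\to\cS\to\Lambda\otimes\cO(m)\to\cS(m)\to0.\]
Our map is $\Lambda\otimes P\to H^0(\cS(m))$ followed by restriction to the common zeros. By the Koszul resolution of $(p_1,p_2)$, its kernel has dimension at most $3h^0(\cS)+h^1(\cS(-m))$.

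The exact sequence shows that $\cS$ has Chern character $2^{w-1}(1,m/2,0)$. Hence $\chi(\cS(-m))=2^{w-1}(1-3m/4)$. Both $h^0(\cS(-m))$ and $h^2(\cS(-m))=h^0(\cS(-3))$ are at most $h^0(\cS)$. So the kernel has dimension at most $5h^0(\cS)+2^wm$, and it suffices to prove that $h^0(\cS)\le2^wm^{3/2}$.

We have $H^0(\cS)=\{f\in\Lambda\otimes P:q\wedge f=0\}$. After a change of basis in $\C^w$, we can write
\[q=\sum_{i=0}^mx^i\alpha_i,\qquad\alpha_i=\sum_{j=0}^{m-i}y^je_{ij},\qquad f=\sum_{k=0}^mx^kf_k(y),\quad\deg f_k\le m-k.\]
The equations are $\sum_{i+k=n}\alpha_i\wedge f_k=0$ for all $n$. Rescale $e_{ij}$ by $\tau^{i^2}$ and $f_k$ by $\tau^{k(k+1)}$. For fixed $i+k$, the exponent $i^2+k(k+1)$ has a unique minimum, at $i=k$ or $i=k+1$ according to parity. Divide each equation by its lowest power of $\tau$, and let $\tau\to0$. By semicontinuity,
\[h^0(\cS)\le2^w+\sum_{k=0}^{m-1}\dim\{f_k:\alpha_k\wedge f_k=\alpha_{k+1}\wedge f_k=0\}.\]

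Put $l=m-k$. On $\PP^1$, the map $\alpha_k\colon\cO(-l)\to\cO^{l+1}$ has cokernel $\cO(1)^l$. So the kernel of $\alpha_k\wedge$ on $\bigwedge^\bullet\cO^{l+1}$ is $(\cO\oplus\cO(-1))^{\otimes l}$. The vector $\alpha_{k+1}$ involves $l$ different generators, and the same holds for it with $l-1$ in place of $l$. The common kernel in $\Lambda\otimes\cO$ is therefore a sum of $2^{w-2l-1}$ copies of $(\cO\oplus\cO(-1))^{\otimes(2l-1)}$. Twisting by $\cO(l)$, the $k$-th term above equals
\[2^{w-2}\,\EE\max(0,l+1-\zeta),\]
where $\zeta$ is binomial with parameters $2l-1$ and $1/2$. Since $\EE(l+1-\zeta)^2=2+l/2\le4m$, this is at most $2^{w-1}\sqrt m$. Thus $h^0(\cS)\le2^w(1+\frac12m^{3/2})\le2^wm^{3/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{severi}}
Take $\nu<r/w$. For $x\in\Pi$ and a multi-index $\alpha$ with $|\alpha|\le m$, let $f_{x,\alpha}\in V$ be the section of least norm with $m$-jet $(z-x)^\alpha$ at $x$ and zero $m$-jet on $\Pi\setminus\{x\}$. It exists by Proposition \ref{interp}. Let $\Pi'$ be the set of $x\in\Pi$ such that all $\|f_{x,\alpha}\|\le C_0$, and such that the translate of $U$ containing $x$ has at most $C_0$ points of $\Pi$. Its density $\nu'$ tends to $\nu$ as $C_0\to\infty$. We fix $C_0$.

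Let $\mathcal P=\bigoplus_{x\in\Pi'}P$, with the monomials $u^\alpha_x$ as an orthonormal basis. For small $t>0$, define $S\colon\mathcal P\to V$ as follows. To get $Su_x^\alpha$, restrict $t^{-|\alpha|}f_{x,\alpha}$ to the ball of radius $R_t$ about $x$, extend it by zero, and project it orthogonally to $V$. These balls have bounded overlap, so $S$ is uniformly bounded. By dominated convergence, we can choose $R_t$ so large that
\[\EE\sum_{x\in\Pi'\cap U}\sum_\alpha\big\|Su_x^\alpha-t^{-|\alpha|}f_{x,\alpha}\big\|^2\le t^2.\]
For $x,y\in\Pi'$, define an error term by
\[(Su_x^\alpha)(y+tu)=\delta_{xy}u^\alpha+\varepsilon_{x,\alpha,y}(u).\]
On the ball $|z-y|\le Rt$, a section $f$ differs from its $m$-jet at $y\in\gamma U$ by $O(t^{m+1})\|f\|_{L^2(\gamma U')}$. We sum over $y$, and use invariance to exchange the roles of $x$ and $y$. For each fixed $R$, this gives
\begin{equation}\label{error}
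\EE\sum_{y\in\Pi'\cap U}\ \sum_{x,\alpha}\ \sup_{|u|\le R}|\varepsilon_{x,\alpha,y}(u)|^2=O(t^2).
\end{equation}

Now form $s$, $\phi$ and $Z$ from $t$ and $S$ as in \eqref{gauss}, using the same Gaussian coefficients for all $t$. By \eqref{error}, at a point $y\in\Pi'$ the functions $s_i(y+tu)$ and $\phi_i(y+tu)$ converge in probability, uniformly on compact sets, to independent Gaussian elements $p_i$ and $q_i$ of $P$. Almost surely, the limits satisfy the hypotheses of Proposition \ref{plane}.

Put $n_0=2^w(w-6m^{3/2})$, where $m$ is large enough that $n_0>0$. For $y\in\Pi'$, let $Z_y$ be the set of points of $Z$ in the ball $|z-y|<Rt$, and consider
\[D_y\colon\Lambda\otimes P\to\bigoplus_{z\in Z_y}\Lambda_{\phi(z)},\qquad f\mapsto\Big(f\big(\tfrac{z-y}t\big)\Big)_{z}.\]
Let $\Pi_t$ be the set of $y\in\Pi'$ such that this ball meets none of the others, $Z_y$ has $m^2$ points, and $D_y$ has at least $n_0$ singular values greater than $1/R$. Let $\nu_t$ be its density. The zeros of $(p_1,p_2)$ are simple, so they persist under small perturbations. Hence, by Proposition \ref{plane}, for any $\epsilon>0$ we can choose $R$ so that $\nu_t\ge\nu'-\epsilon$ for all small $t$.

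Put $Z_0=\bigcup_{y\in\Pi_t}Z_y$. Let $\Phi$ be the composite of $1\otimes S$ with the evaluation map of Proposition \ref{upper}, written in our trivialisations. Let $D$ be the direct sum of the $D_y$ for $y\in\Pi_t$, extended by zero. By \eqref{error}, $\|\Phi-D\|_2^2=O(t^2)$.

There is a submodule of $\Lambda\otimes\mathcal P$ of dimension at least $n_0\nu_t$ on which $\|Dv\|\ge\|v\|/R$. On its intersection with $\ker\Phi$, the same lower bound holds for $\Phi-D$. So that intersection has dimension $O(t^2)$. By Proposition \ref{upper},
\[n_0(\nu'-\epsilon)-O(t^2)\le\operatorname{rank}\Phi\le2^{w-2}L^2.\]
We let $t\to0$, then $\epsilon\to0$, $C_0\to\infty$ and $\nu\to r/w$. The result is
\[4r\Big(1-\frac{6m^{3/2}}w\Big)\le L^2.\]
Since $w>m^2/2$, the theorem follows by letting $m\to\infty$.\qed

\section{Stable Godeaux surfaces}\label{s4}

\subsection{Finiteness}
\begin{proof}[Proof of Theorem \ref{C}]
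Suppose that $\Gamma=\pi_1(X^0)$ is infinite. By Lemma \ref{index} and \eqref{hyp}, the dimension $r$ of $H^0_{(2)}(K_M)$ satisfies $4r>K_X^2$. Blowing up does not change this space, and its base ideal is invariant. After blowing up finitely many orbits, we may assume that the base ideal is $\cO(-E)$ for an invariant effective divisor $E$.

Put $L=K_M-E$. By cocompactness, multiplication by the equation $\sigma$ of $E$ is an isomorphism $H^0_{(2)}(L)\to H^0_{(2)}(K_M)$, and $L$ is generated by its $L^2$ sections. On the projective surface $M/\Gamma$, the class $L$ is nef, and $L\cdot K_X\le K_M\cdot K_X=K_X^2$. The Hodge index theorem gives $L^2\le K_X^2<4r$. By Theorem \ref{severi}, $M$ has uncountably many irreducible compact curves, and Proposition \ref{fib} provides the fibration $X\to B$.

Its general fibre has genus $g\ge2$, because $K_X$ is ample. Since $\pi_1^{\orb}(B)$ is infinite, the orbifold canonical class of $B$ has degree $\kappa\ge0$, and there is a finite Galois orbifold covering $B'\to B$ by an ordinary curve. Let $N$ be its degree, so that $2g(B')-2=N\kappa$. Let $Y\to X$ be the corresponding covering. The minimal model of $Y$ is fibred over $B'$ and has $K^2\le K_Y^2=NK_X^2$. The slope inequality $K_f^2\ge(4-4/g)\chi_f$ for this fibration \cite{X} gives
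\begin{equation}\label{slope}
K_X^2\ge\frac{4(g-1)}g\cdot\frac{\chi(\cO_Y)}N+\frac{2(g^2-1)}g\,\kappa.
\end{equation}
By Lemma \ref{index}, it follows that $K_X^2\ge2\chi(\cO_X)-\frac16\delta(X)$. This proves the last assertion, whose hypothesis implies \eqref{hyp}.
\end{proof}

We will use the following parity statement twice.

\begin{lem}\label{parity}
Let $Y\to X$ be an abelian covering of odd degree between projective surfaces with Du Val singularities, \'etale over $X^0$. Then $\chi(\cO_Y)\equiv\chi(\cO_X)\bmod2$.
\end{lem}

\begin{proof}
The nontrivial eigensheaves come in pairs $\cO_X(\pm D)$, where $D$ is a torsion Weil divisor. As $K_X$ is Cartier, $\chi(-D)=\chi(K_X+D)=\chi(D)+K_X\cdot D=\chi(D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The case $\delta<6$ is contained in Theorem \ref{C}. Suppose that $X$ has Du Val singularities, $\delta<9$, and $\pi_1(X^0)$ is infinite. Then \eqref{hyp} holds, and we keep the notation of the previous proof. We have $B=\PP^1$ because $q(X)=0$, and $\chi(\cO_Y)>N/4$ by Lemma \ref{index}. So \eqref{slope} gives $2(g^2-1)\kappa<1$.

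Since $K_X$ is Cartier, the multiplicity of each fibre divides $2g-2$. Thus $\kappa$ is an integer multiple of $1/(2g-2)$, and so $\kappa=0$. The multiplicities are $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. We take $B'\to B$ cyclic of degree $N=2,3,4,6$ respectively. The conditions
\[N\mid2g-2,\qquad\frac N4<\chi(\cO_Y)\le\frac{Ng}{4(g-1)}\]
leave $(N,g,\chi(\cO_Y))=(2,2,1)$, $(3,4,1)$ or $(6,4,2)$.

Suppose $N=3$. Irregular minimal surfaces of general type satisfy $K^2\ge2p_g$ \cite{Deb}, so $Y$ has $p_g=q=1$ and $K^2=3$. The Albanese fibres of such a surface have genus $2$ or $3$ \cite{CC}, whereas $g=4$.

Suppose $N=2$ or $6$, and let $Y_2\to X$ be the intermediate double covering. On the minimal resolution of $X$, write each fibre of even multiplicity as $2D+C_1+\dots+C_k$, where the $C_i$ are distinct exceptional $(-2)$-curves. Each $C_i$ meets an even number of the others. They lie in Dynkin diagrams, so they are disjoint. Thus $D^2=-k/2$, while $K\cdot D=g-1$ is odd. By adjunction, $k\equiv2\bmod4$. The double cover formula gives $\chi(\cO_{Y_2})=2-\frac14\sum k$, summed over these fibres.

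For $N=2$ there are four such fibres, so $\chi(\cO_Y)\le0$, a contradiction. For $N=6$ there are two, so $\chi(\cO_{Y_2})=1$, because $Y_2$ is of general type. Then Lemma \ref{parity}, applied to $Y\to Y_2$, contradicts $\chi(\cO_Y)=2$.
\end{proof}

\subsection{Degenerations of $\ZZ/3$-Godeaux surfaces}
Let $X$ be as in Theorem \ref{A}, with smoothing $X_t$. By Theorem \ref{B}, the group $\Gamma=\pi_1(X^0)$ is finite. Let $N$ be its order and $Y\to X$ the corresponding covering. Then $K_Y^2=N$ and $q(Y)=0$. We write $\chi=\chi(\cO_Y)$.

The Milnor fibre at $p$ has fundamental group $G_p/(G_p\cap\mathrm{SL}_2)$. By the Seifert--van Kampen theorem, $\pi_1(X_t)$ is the quotient of $\Gamma$ by the normal subgroup generated by the images of the groups $G_p\cap\mathrm{SL}_2$. In particular, $\Gamma$ surjects onto $H_1(X_t,\ZZ)=\ZZ/3$. Theorem \ref{A} follows from the next two propositions.

\begin{prop}
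If $X$ has Du Val singularities and $\delta(X)<6$, then $N=3$.
\end{prop}

\begin{proof}
Lemma \ref{index} gives $N<2\chi$. Choose $\gamma\in\Gamma$ of $3$-power order with nontrivial image in $\ZZ/3$. All stabilisers map trivially to $\ZZ/3$, so neither $\gamma$ nor $\gamma^2$ fixes a point of $Y$. The holomorphic Lefschetz number of $\gamma$ is therefore zero. It is a sum of $\chi$ roots of unity of $3$-power order, and so $3\mid\chi$.

Suppose that $N<3\chi-10$, that is, $K_Y^2<3p_g(Y)-7$. By \cite[Th\'eor\`eme 5.5]{Be}, the canonical map of $Y$ has degree two onto a ruled surface, which is rational since $q(Y)=0$. The canonical involution $\iota$ commutes with $\gamma$, and $\gamma$ has a fixed point on the rational surface $Y/\iota$. Then $\gamma^2$ has a fixed point on $Y$, which is impossible.

Thus $3\chi-10\le N<2\chi$, with both $N$ and $\chi$ divisible by $3$. The solutions are $(N,\chi)=(3,3)$ and $(9,6)$. Lemma \ref{parity} excludes the second.
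\end{proof}

\begin{prop}
If $\delta(X)<8/3$, then $N=3$.
\end{prop}

\begin{proof}
We first show that $\Gamma$ is abelian. This is clear if $N\le9$, since $\Gamma$ has a quotient of order three. Assume $N\ge12$. Lemma \ref{index} gives $N<9\chi/7$, so $\chi\ge10$ and $N<2\chi-6$. By Noether's inequality, the minimal resolution $\pi\colon M\to Y$ is not of general type. Hence it has a canonical elliptic fibration over $\PP^1$. If $F$ is a fibre, then $K_M$ is linearly equivalent to $(\chi-2)F$ plus an effective vertical divisor.

Write $\pi^*K_Y=K_M+\sum a_jE_j$, with all $a_j\ge0$. Since $\pi^*K_Y\cdot F>0$, some $E_j$ is horizontal. Any horizontal $E_j$ has $K_M\cdot E_j\ge\chi-2$, so $E_j^2\le-\chi$ and $a_j\ge1-2/\chi$. If there were two such curves, we would have
\[N=\pi^*K_Y\cdot K_M\ge(\chi-2)\sum a_jE_j\cdot F\ge\frac{2(\chi-2)^2}\chi.\]
For $\chi\ge10$, no integer $N<9\chi/7$ satisfies this. So the horizontal curve is unique, and $\Gamma$ fixes its image in $Y$. Then $\Gamma$ is a quotient of $G_p$ for a point $p$ which is not Du Val, and so $\Gamma$ is cyclic.

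Now suppose that the abelian group $\Gamma$ is not $\ZZ/3$. Then there is a surjection $\Gamma\to\ZZ/m$, with $m$ prime or $m=9$, which does not factor through $H_1(X_t,\ZZ)$. Let $Y'\to X$ be the associated covering. We compute $\chi(\cO_{Y'})$ from \eqref{chi}.

Since $\delta<8/3$, every singularity is cyclic, of some order $dn^2$ and index $n$, with $d\le2$. At most one has $d=2$. The surjection kills $G_p\cap\mathrm{SL}_2$ exactly when $m_p\mid n$. In that case $d'_p=dm_p$, and $p$ does not contribute to \eqref{chi}. By our choice of surjection, there is a point with $m_p\nmid n$.

If $m$ is prime, such a point has $m=d=2$ and $d'_p=1$, and it is unique. Then $\chi(\cO_{Y'})=2-\frac14$, which is absurd. If $m=9$, each such point has $m_p=9$, $\gcd(n,9)=3$ and $d'_p=d$. It contributes at least $8d/9$ to $\delta$, so the sum $\sum d$ over these points is $1$ or $2$. Then $\chi(\cO_{Y'})=9-\frac23\sum d$ is again not an integer.
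\end{proof}

\end{document}
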